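\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tmix}{\mathrm{t}_{\mathrm{mix}}}
\newcommand{\wmix}{\mathrm{w}_{\mathrm{mix}}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\gain}{\mathrm{gain}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\morb}{\mu_{\mathrm{orb}}}
\title{A characterization of cutoff on abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We give a necessary and sufficient condition for cutoff that applies to all random walks on finite abelian groups, and more generally to all conjugacy-invariant random walks on finite groups. Neither sparsity nor reversibility is assumed. Cutoff occurs if and only if the product condition holds and mixing cannot be accelerated by prescribing a bounded pattern of jumps that the walk has a fair chance of producing by itself. This is a counterpart for mixing times of the Friedgut--Bourgain criterion for sharp thresholds. As an application, on abelian Cayley graphs whose generators are equivalent under automorphisms, the product condition characterizes cutoff up to degree $|G|^{o(1/\log\log|G|)}$, far beyond the known range $O(\log|G|)$. Walks built from constraint satisfaction problems show that this exponent is optimal and that arbitrarily long patterns are needed.
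\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{Main estimate}
Let $G$ be a finite group with at least two elements, and let $\mu$ be a probability measure whose support $S$ generates $G$. We always assume that
\begin{equation}\label{central}
\mu(g^{-1}sg)=\mu(s)\qquad\text{for all }g,s\in G,
\end{equation}
which is no restriction when $G$ is abelian. The random walk $(X_t)_{t\ge0}$ starts at the identity and, at rate one, is multiplied on the right by an independent \emph{jump} with law $\mu$. Write $\dd(t)$ for the total-variation distance between the law of $X_t$ and the uniform law $\cU$. The mixing time and the width of the mixing window are
\[
\tmix(\varepsilon):=\inf\{t\ge0\colon\dd(t)\le\varepsilon\},\qquad
\wmix(\varepsilon):=\tmix(\varepsilon)-\tmix(1-\varepsilon).
\]
We set $\tmix:=\tmix(1/(2e))$ and denote by $\gap$ the spectral gap of the symmetrized generator.

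A small spectral gap is one well-known cause of a wide window. We show that there is exactly one other cause, which we now describe.

A \emph{word} is a finite, possibly empty, sequence $w=(w_1,\dots,w_j)$ in $S$. Its length, product and weight are $|w|:=j$, $\overline w:=w_1\cdots w_j$ and $\mu(w):=\mu(w_1)\cdots\mu(w_j)$. We write $w\sqsubseteq y$, and call $w$ a \emph{subword} of $y$, if $w$ is obtained from $y$ by deleting letters. For an integer $k\ge1$, a \emph{$k$-seed} is a random word $Y$ such that
\begin{equation}\label{seed}
|Y|\le k\qquad\text{and}\qquad \PP(w\sqsubseteq Y)\le k\,(\tmix)^{|w|}\mu(w)\quad\text{for every word }w.
\end{equation}
The expected number of occurrences of $w$ among the jumps made by time $t$ is $t^{|w|}\mu(w)/|w|!$. Thus \eqref{seed} forbids $Y$ to favor patterns that the walk rarely produces. For example, take at most $k$ of the jumps made before $\tmix$, selected by any rule, and condition on any event of probability at least $1/k$. The result is a $k$-seed.

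Now give the walk a head start by launching it from $\overline Y$, with $Y$ independent of $X$. Let $\dd_Y(t)$ and $\tmix^Y(\varepsilon)$ be the distance to equilibrium and the mixing time of $(\overline YX_t)_{t\ge0}$. The time that can be saved in this way is
\[
\gain_k(\varepsilon):=\sup\left\{\tmix(\varepsilon)-\tmix^Y(\varepsilon)\colon Y\text{ is a $k$-seed}\right\}\ \ge\ 0.
\]
Our main result compares this quantity with the window, in both directions.

\begin{theorem}[Window versus gain]\label{th:main}
Fix $\varepsilon\in(0,1/2)$ and $\delta\in(0,1)$.
\begin{enumerate}[(i)]
\item There is an integer $k=k(\varepsilon,\delta)$ such that, for every pair $(G,\mu)$,
\[
\wmix(\varepsilon)\ \le\ \gain_k(\varepsilon)+\frac{k}{\gap}+\delta\,\tmix.
\]
\item For every $k\ge1$ there is $\eta=\eta(k,\varepsilon,\delta)\in(0,\varepsilon]$ such that, for every pair $(G,\mu)$,
\[
\gain_k(\varepsilon)\ \le\ \wmix(\eta)+\delta\,\tmix.
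\]
\end{enumerate}
\end{theorem}

The substance is in (i). Once the walk has a small chance of being mixed, a bounded number of well-chosen jumps make it almost completely mixed shortly afterwards. This number depends on neither the group nor the jump distribution.

\subsection{Implications for cutoff}
Let $(G,\mu)$ depend on a parameter $n\to\infty$, which we omit from the notation. We write $u\ll v$ or $v\gg u$ when $u/v\to0$. There is \emph{cutoff} if $\wmix(\varepsilon)\ll\tmix$ for each $\varepsilon\in(0,1/2)$. By \eqref{central} the generator is a normal operator, so it has an eigenvalue with real part $-\gap$, and $2\dd(t)\ge e^{-t\,\gap}$. Hence cutoff forces the \emph{product condition} $\gap\,\tmix\gg1$.

Blachar, Hermon and Salez \cite{BHS} proved the converse for logarithmically sparse abelian walks and showed that it fails just beyond that regime. They also pointed out that no exact characterization of cutoff was known on abelian groups. Theorem~\ref{th:main} immediately provides one.

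\begin{corollary}[Characterization of cutoff]\label{co:char}
A sequence of abelian, or conjugacy-invariant, random walks exhibits cutoff if and only if
\[
\gap\,\tmix\gg1\qquad\text{and}\qquad\gain_k(\varepsilon)\ll\tmix\quad\text{for all fixed }k\ge1,\ \varepsilon\in(0,1/2).
\]
\end{corollary}

The classical way to destroy cutoff while keeping the product condition is to add uniformly distributed jumps at a rate of order $1/\tmix$; see \cite[Section 1.5]{SalezNotes}. One such jump is then an effective seed. Corollary~\ref{co:char} says that every counterexample is a variant of this one, in which the special jump is replaced by a bounded pattern of jumps.

Effective seeds can be ruled out without locating the mixing time. We do so using symmetry. Let $\mu_\star:=\min_{s\in S}\mu(s)$. The automorphisms of $G$ that preserve $\mu$ partition $S$ into orbits, and we let $\morb\ge\mu_\star$ be the smallest mass of an orbit.

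\begin{theorem}[Symmetry criterion]\label{th:sym}
Cutoff occurs whenever the product condition holds and
\begin{equation}\label{criterion}
\gap\,\tmix\,\exp\left(c\,\morb\,\tmix\right)\ \gg\ \log\left(2+\frac1{\mu_\star\tmix}\right)\qquad\text{for every fixed }c>0.
\end{equation}
\end{theorem}

Without the exponential factor, \eqref{criterion} is the criterion of \cite[Corollary 1]{BHS}, which is therefore a special case. The exponential factor matters most when there is a single orbit. Call the Cayley graph $\mathrm{Cay}(G,S)$ \emph{homogeneous} if $S$ is an orbit of some group of automorphisms of $G$.

\begin{corollary}[Almost polynomial degrees]\label{co:hom}
Consider simple random walks on homogeneous abelian Cayley graphs with $|G|\to\infty$. If $\tmix\gg\log\log(2+|S|)$, then cutoff is equivalent to the product condition. This applies in particular whenever
\[
|S|=|G|^{o(1/\log\log|G|)}.
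\]
\end{corollary}

Without homogeneity, the optimal range is $|S|=O(\log|G|)$ \cite{BHS}. Our last result shows that both conditions in Corollary~\ref{co:hom} are optimal, and that no single value of $k$ suffices in Corollary~\ref{co:char}.

\begin{theorem}[Sharpness]\label{th:sharp}
Each of the following is achieved by a sequence of undirected homogeneous abelian Cayley graphs with $\gap=\Omega(1)$, $\tmix\to\infty$ and no cutoff.
\begin{enumerate}[(i)]
\item The quantities $\tmix$, $\log\log|S|$, $\log\log|G|$ and $\log|G|/\log|S|$ are all of the same order.
\item For a prescribed $k\ge1$, we have $\gain_k(\varepsilon)\ll\tmix$ for every $\varepsilon\in(0,1/2)$.
\end{enumerate}
\end{theorem}

\subsection{Related work}
Most general results on cutoff give sufficient conditions. The varentropy method \cite{Salez,PS1} applies to non-negatively curved chains, and thus to the walks considered here; see also \cite{Okamura}. It requires $\gap\,\tmix$ to dominate $\log(1/\mu_\star)$. The work \cite{BHS}, which is our starting point, lowers this to $\log(1/(\mu_\star\tmix))$ on abelian groups by viewing the walk as a function of independent Poisson variables. We use the same point of view. That paper also gives a sharp quantitative bound on the window, which our method does not recover. Another sufficient condition, based on Poincar\'e constants out of equilibrium, appears in \cite{PS2}. For reversible chains, cutoff is equivalent to the concentration of the hitting times of certain extremal sets \cite{BHP}. This does not identify which features of a jump distribution prevent cutoff.

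For uniformly random generators, cutoff is known on abelian groups \cite{HOT} and now on arbitrary finite groups \cite{Zhu}. On nilpotent groups, \cite{Huang,HHS} reduce mixing to the abelianization under suitable assumptions. Our proofs rely on \eqref{central}, so they do not settle \cite[Conjecture 1]{HHS} for general walks on nilpotent groups.

The analogy between cutoff and sharp thresholds of monotone properties is mentioned in \cite{SalezNotes}. Here we turn it into a proof. Friedgut and Bourgain \cite{FB} showed that coarse thresholds are caused by bounded configurations, called boosters; see also \cite{Hunting,Hatami}. Our Lemma~\ref{lm:bourgain} adapts Bourgain's argument, as presented in \cite[Chapter 10]{OD}. Condition \eqref{seed} is a form of the spread condition of \cite{Talagrand,FKNP}. The difficulty is that being mixed is not a monotone Boolean function of the jumps. We replace it with a real-valued function whose influences are controlled by an entropy production. The same production bound supplies a substitute for monotonicity.

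\section{Proof of the main estimate}
From now on we write $T:=\tmix$. Densities on $G$ are taken with respect to $\cU$. At any time $t>0$, the density of the walk is positive, whatever its initial law.

\subsection{Planting jumps}
Fix $t>0$. The jumps made during $[0,t]$ form a Poisson process $\omega$ on $[0,t]\times S$ with intensity $\lambda:=\dd r\otimes\mu$. For a finite configuration $\xi$, let $X(\xi)$ be the product of its marks in chronological order, so that $X_t=X(\omega)$. Assumption \eqref{central} has two consequences.
\begin{enumerate}[(a)]
\item If $\xi$ is deterministic and spells the word $w$, then $X(\omega\cup\xi)$ has the law of $\overline wX_t$. Indeed, the law of an increment commutes under convolution with every measure.
\item If $r$ is fixed and $s\sim\mu$ is independent of $\omega$, then $\big(X(\omega),X(\omega\cup\{(r,s)\})\big)$ has the law of $(X_t,X_ts)$. Indeed, $xsy=xy(y^{-1}sy)$, and $y^{-1}sy\sim\mu$ for each $y$.
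\end{enumerate}
With the notation $\int\cdot\,\dd\xi:=\sum_{j\ge0}\frac1{j!}\int\cdot\,\dd\lambda^{\otimes j}$, the Mecke formula \cite[Chapter 4]{LP} states that
\[
\EE\sum_{\xi\subseteq\omega}g(\xi,\omega)=\int\EE\, g(\xi,\omega\cup\xi)\,\dd\xi\qquad\text{for all measurable }g\ge0.
\]

To \emph{plant} a random word $Y$, sample $|Y|$ independent uniform times in $[0,t]$, sort them, and mark them with the successive letters of $Y$. The resulting configuration $\zeta$ is always taken independent of $\omega$. By (a), $X(\omega\cup\zeta)$ has the law of $\overline YX_t$. A second-moment computation shows that planting a seed cannot make a rare event likely.

\begin{lemma}[Planting]\label{lm:plant}
Suppose that $|Y|\le k$ and $\PP(w\sqsubseteq Y)\le A\,t^{|w|}\mu(w)$ for all words $w$. Then, for every measurable $g\ge0$,
\[
\big(\EE\, g(\omega\cup\zeta)\big)^2\le A(2k)^k\,\EE\big[g(\omega)^2\big].
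\]
The same holds if we keep only the points of $\zeta$ whose ranks lie in a given subset of $\{1,\dots,k\}$.
\end{lemma}
\begin{proof}
Let $p$ be the density of the law of $\zeta$ with respect to $\dd\xi$. Let $\rho(\xi):=\int p(\xi\cup\xi')\,\dd\xi'$ be its correlation function, characterized by $\EE\sum_{\xi\subseteq\zeta}g(\xi)=\int g\rho\,\dd\xi$. Given $Y$, the $j$-point correlation function of the planting times is at most $(k/t)^j$. If $\xi$ spells a word $w$ of length $j\le k$, it follows that, almost everywhere,
\[
\rho(\xi)\le\frac{\PP(w\sqsubseteq Y)}{\mu(w)}\left(\frac kt\right)^j\le Ak^k.
\]
Deleting points from $\zeta$ can only decrease $\rho$. By the Mecke formula, the law of $\omega\cup\zeta$ has density $Z(\omega):=\sum_{\xi\subseteq\omega}p(\xi)$ with respect to that of $\omega$. A second application gives
\[
\EE\big[Z(\omega)^2\big]=\EE\, Z(\omega\cup\zeta)=\EE\sum_{\xi\subseteq\zeta}\sum_{\xi'\subseteq\omega}p(\xi\cup\xi')=\EE\sum_{\xi\subseteq\zeta}\rho(\xi)\le A(2k)^k.
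\]
The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

This already yields the easier half of the main estimate.

\begin{proof}[Proof of Theorem \ref{th:main}(ii)]
Let $Y$ be a $k$-seed, let $t:=\tmix^Y(\varepsilon)+\delta T$, and let $f$ be the density of $X_t$. The set $B:=\{f\le4\}$ has $\cU(B)\ge3/4$, so $\PP(\overline YX_t\in B)\ge1/4$. Lemma~\ref{lm:plant} applies with $A=k\delta^{-k}$, and gives
\[
1-\dd(t)=\EE_\cU[f\wedge1]\ge\frac{\PP(X_t\in B)}4\ge\frac1{64A(2k)^k}.
\]
Let $\eta$ be the minimum of $\varepsilon$ and the right-hand side. Then $\tmix(1-\eta)\le\tmix^Y(\varepsilon)+\delta T$ and $\tmix(\varepsilon)\le\tmix(\eta)$, which proves the claim.
\end{proof}

\subsection{A soft indicator of mixing}
In this subsection, $(Z_t)$ is the walk started from an arbitrary law and $f_t$ is the density of $Z_t$. We first record the standard fact that a bounded density is close to being mixed.

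\begin{lemma}[Bounded densities]\label{lm:finish}
For $B\ge1$ and $r,t\ge0$, the total-variation distance between the law of $Z_{t+r}$ and $\cU$ is at most
$\PP(f_t(Z_t)>B)+\sqrt B\,e^{-r\,\gap}$.
\end{lemma}
\begin{proof}
Split $f_t$ into $f_t\one_{f_t>B}$ and $f_t\one_{f_t\le B}$, center both parts, and let them evolve for time $r$. The first centered part has $L^1$ norm at most $2\PP(f_t(Z_t)>B)$, and this norm does not increase. The second has $L^2$ norm at most $\sqrt B$, and this norm decays at rate $\gap$.
\end{proof}

For $a\in(0,1/2]$, define
\[
F_{a,t}:=(1+f_t)^{-a},\qquad H_a(t):=\EE\,F_{a,t}(Z_t)\in[0,1].
\]
When $a$ is small, $F_{a,t}$ is close to $1$ where the density is moderate and close to $0$ where it is huge. The derivative of $H_a$ controls the increments of $F_{a,t}$ through the asymmetric cost
\[
\ell_a(z):=\begin{cases}z^2/a&\text{if }z\le a,\\ z&\text{if }z\ge a.\end{cases}
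\]
This cost heavily penalizes decreases, and it is linear on large increases. These two features will replace monotonicity and Boolean values, respectively.

\begin{lemma}[Production bound]\label{lm:prod}
For all $t>0$ and $a\in(0,1/2]$,
\[
\sum_{s\in S}\mu(s)\,\EE\,\ell_a\big(F_{a,t}(Z_ts)-F_{a,t}(Z_t)\big)\ \le\ 6H_a'(t).
\]
\end{lemma}
\begin{proof}
Put $\varphi(u):=(1+u)^{-a}$ and $h(u):=u\varphi(u)$, so that $H_a(t)=\EE_\cU[h(f_t)]$. Direct differentiation gives
\begin{equation}\label{phi}
|u\varphi'(u)|\le a,\qquad -h''(u)=|\varphi'(u)|\,\frac{2+(1-a)u}{1+u}\ge\frac{|\varphi'(u)|}2.
\end{equation}
By the forward equation and the translation invariance of $\cU$,
\[
H_a'(t)=\frac1{|G|}\sum_{x,s}\mu(s)\,b\big(f_t(x),f_t(xs)\big),\qquad b(u,v):=h(v)+h'(v)(u-v)-h(u).
\]
By Taylor's formula, $b(u,v)$ is the integral of $|u-w|\,|h''(w)|$ over $w$ between $u$ and $v$. Substitute $z=\varphi(w)-\varphi(u)$. The first part of \eqref{phi} gives $|u-w|\ge u|1-e^{-z/a}|$. With $\Delta:=\varphi(v)-\varphi(u)$, the second part then gives
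\[
b(u,v)\ge\frac u2\int_0^\Delta\big(1-e^{-z/a}\big)\dd z=\frac{ua}2\left(e^{-\Delta/a}-1+\frac\Delta a\right)\ge\frac u6\,\ell_a(\Delta).
\]
The last step uses that $e^{-r}-1+r$ is at least $r^2/3$ for $r\le1$, and at least $r/3$ for $r\ge1$.
\end{proof}

\subsection{A one-sided version of Bourgain's theorem}
Let $x_0,\dots,x_n$ be independent random variables, each taking finitely many values, and let $g$ be a function of them. Write $\EE_i$ for averaging over $x_i$, and set $\nabla_ig:=g-\EE_ig$ and $g^B:=\EE[g\mid x_i,\,i\in B]$. The Efron--Stein decomposition $g=\sum_Ag_A$ over subsets of $\{0,\dots,n\}$ is orthogonal and satisfies
\[
g^B=\sum_{A\subseteq B}g_A,\qquad g_A=\sum_{B\subseteq A}(-1)^{|A\setminus B|}g^B,\qquad\nabla_ig=\sum_{A\ni i}g_A.
\]
The square function $Q_m(g):=(\sum_{|A|\le m}g_A^2)^{1/2}$ is subadditive in $g$, and $\|Q_m(g)\|_2\le\|g\|_2$. The next inequality is due to Bourgain. We recall the short proof from \cite[Section 10.4]{OD}.

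\begin{lemma}[Square function]\label{lm:square}
For $q\in\{4/3,4\}$, we have $\|Q_m(g)\|_q\le7^m\|g\|_q$.
\end{lemma}
\begin{proof}
Let $c=\pm1/4$. For a real number $u$ and a centered variable $\chi$,
\[
\EE(u+\chi)^4-\EE(u+c\chi)^4=\EE\Big[\chi^2\big(6(1-c^2)u^2+4(1-c^3)u\chi+(1-c^4)\chi^2\big)\Big]\ge0,
\]
because the quadratic form has negative discriminant. So the self-adjoint operator $\EE_i+c\nabla_i$ is a contraction of $L^4$, and by duality of $L^{4/3}$. Composing over $i$, we obtain for any signs $(r_i)$
\[
\Big\|\sum_A4^{-|A|}g_A\prod_{i\in A}r_i\Big\|_q\le\|g\|_q.
\]
For uniform signs and real coefficients $c_A$, Bonami's inequality \cite[Chapter 9]{OD} states that $(\sum_A3^{-|A|}c_A^2)^{1/2}$ is at most the $L^{4/3}$ norm of $\sum_Ac_A\prod_{i\in A}r_i$, hence at most its $L^4$ norm. Raise the previous display to the power $q$, average over the signs, and use $4\sqrt3\le7$.
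\end{proof}

\begin{lemma}[One-sided boosters]\label{lm:bourgain}
For all $v\in(0,1)$ and $\Lambda\ge1$, there are an integer $m\ge1$ and $\tau,a_0\in(0,1/2]$ with the following property. Let $\Phi=\Phi(x_0,\dots,x_n)\in[0,1]$ satisfy
\[
\Var\,\Phi\ge v\qquad\text{and}\qquad\sum_{i=1}^n\EE\,\ell_a(\nabla_i\Phi)\le\Lambda\quad\text{for some }a\in(0,a_0].
\]
Then, with probability at least $\tau$, some set $B\ni0$ with $|B|\le m+1$ satisfies $\Phi^B\ge\EE\Phi+\tau$.
\end{lemma}
\begin{proof}
Write $\nabla_i\Phi=\alpha_i+\beta_i$, where $\alpha_0:=0$ and $\alpha_i:=\nabla_i\Phi\,\one_{\nabla_i\Phi\le a}$ for $i\ge1$. Then $|\beta_i|\le1$ and
\begin{equation}\label{split}
\sum_{i\ge0}\|\alpha_i\|_2^2\le a\Lambda,\qquad\sum_{i\ge0}\|\beta_i\|_1\le2\Lambda,\qquad\sum_A|A|\,\|\Phi_A\|_2^2=\sum_{i\ge0}\|\nabla_i\Phi\|_2^2\le2\Lambda.
\end{equation}
All constants chosen below depend only on $v$ and $\Lambda$.

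\emph{Step 1: a small set of coordinates has a visible effect.}
Let $m:=\lceil4\Lambda/v\rceil$ and $W:=\sum_{1\le|A|\le m}\Phi_A^2$. We have $\EE W\ge v/2$ by \eqref{split}, and $\EE W^2\le7^{4m}$ by Lemma~\ref{lm:square}. The Paley--Zygmund inequality gives
\[
\PP(W\ge v/4)\ge 3p,\qquad p:=\frac{v^2}{48\cdot7^{4m}}.
\]
Let $V_i:=Q_m(\nabla_i\Phi)$. For $\theta>0$, we have $(V_i\wedge\theta)^2\le2Q_m(\alpha_i)^2+2\theta^{2/3}Q_m(\beta_i)^{4/3}$. Therefore
\[
\EE\sum_i(V_i\wedge\theta)^2\le2a\Lambda+4\cdot7^{4m/3}\theta^{2/3}\Lambda.
\]
Choose $\theta$ and $a_0$ so that the right-hand side is at most $pv/8$. The random set $N:=\{i\colon V_i>\theta\}$ has $\EE|N|\le2\Lambda/\theta^2$. By Markov's inequality, with probability at least $p$ we have simultaneously
\[
W\ge\frac v4,\qquad\sum_{i\notin N}V_i^2\le\frac v8,\qquad|N|\le M:=\frac{2\Lambda}{p\theta^2}.
\]
On this event, the sets $A\subseteq N$ contribute at least $v/8$ to $W$. One of them thus has $\Phi_A^2\ge v/(8(1+M)^m)$. Since $A\neq\emptyset$, $\Phi_A$ is a signed sum of the at most $2^m$ terms $\Phi^B-\EE\Phi$ with $B\subseteq A$. Hence, for a constant $\rho\in(0,1)$, with probability at least $p$ some $B$ with $|B|\le m$ has $|\Phi^B-\EE\Phi|\ge\rho$.

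\emph{Step 2: the set may be assumed to contain $0$.}
The existence of such a set $B$ avoiding $0$ depends only on $x_1,\dots,x_n$, and we may select $B$ as a function of these variables. As $\Phi^B=\EE_0\Phi^{B\cup\{0\}}$, we then have $|\Phi^{B\cup\{0\}}-\EE\Phi|\ge\rho/2$ with conditional probability at least $\rho/2$. Set $\sigma:=p\rho/4$. In all cases, with probability at least $\sigma$, some $B\ni0$ with $|B|\le m+1$ has $|\Phi^B-\EE\Phi|\ge\sigma$.

\emph{Step 3: the effect may be assumed to be positive.}
If a positive deviation of this kind occurs with probability at least $\sigma/2$, we are done. Otherwise, with probability at least $\sigma/2$, some such $B$ has $\Phi^B\le\EE\Phi-\sigma$. Let $R:=\max_{i\ge1}(\nabla_i\Phi)_-$, so that $\|R\|_2^2\le a\Lambda$. For $i\in B\setminus\{0\}$,
\[
\Phi^{B\setminus\{i\}}-\Phi^B=-(\nabla_i\Phi)^B\le R^B\le2^{(m+1)/2}Q_{m+1}(R).
\]
Removing the elements of $B\setminus\{0\}$ one at a time, we find that, simultaneously for all $B\ni0$ with $|B|\le m+1$,
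\[
\Phi^{\{0\}}\le\Phi^B+m\,2^{(m+1)/2}Q_{m+1}(R).
\]
After decreasing $a_0$, the last term exceeds $\sigma/2$ with probability at most $\sigma/4$. Thus $\PP(\Phi^{\{0\}}\le\EE\Phi-\sigma/2)\ge\sigma/4$. The variable $\Phi^{\{0\}}-\EE\Phi$ is centered, so its positive part has mean at least $\sigma^2/8$. Being at most $1$, it is at least $\sigma^2/16$ with probability at least $\sigma^2/16$. The lemma follows with $\tau:=\sigma^2/16$.
\end{proof}

We now apply this to the walk, with $x_0$ as its initial position. Write $P_tF(x):=\EE F(xX_t)$.

\begin{proposition}[Boosting the walk]\label{pr:boost}
For all $v\in(0,1)$ and $\Lambda\ge1$, there are an integer $m\ge1$ and $\tau,a_0\in(0,1/2]$ with the following property. Let $t>0$, let $y\in G$ be random and independent of $X$, and let $Z:=yX_t$. Suppose that $F\colon G\to[0,1]$ satisfies, for some $a\in(0,a_0]$,
\[
\Var\,F(Z)\ge v\qquad\text{and}\qquad t\sum_s\mu(s)\,\EE\,\ell_a\big(F(Zs)-F(Z)\big)\le\Lambda.
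\]
Then, with probability at least $\tau$, the word of jumps of $X$ during $[0,t]$ has a subword $w$ with $|w|\le m$ and $P_tF(y\overline w)\ge\EE F(Z)+\tau$.
\end{proposition}
\begin{proof}
We discretize time into $n$ slots and let $n\to\infty$, all other data being fixed. Let $x_0:=y$. Let $x_1,\dots,x_n$ be independent, each equal to $s\in S$ with probability $t\mu(s)/n$, and otherwise equal to a blank, read as the identity in products. The word of non-blank letters converges in total variation to the word of jumps during $[0,t]$. In particular, $\Phi:=F(x_0x_1\cdots x_n)$ converges in law to $F(Z)$.

The value $\EE_i\Phi$ is within $t/n$ of the value obtained by making $x_i$ blank. So blank slots contribute $O(1/n)$ to $\sum_{i\ge1}\EE\,\ell_a(\nabla_i\Phi)$. For the other slots, the conjugation used in (b) gives
\[
\sum_{i=1}^n\EE\,\ell_a(\nabla_i\Phi)\ \longrightarrow\ t\sum_s\mu(s)\,\EE\,\ell_a\big(F(Zs)-F(Z)\big).
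\]
Thus Lemma~\ref{lm:bourgain} applies for large $n$ with parameters $(v/2,2\Lambda)$. Finally, let $B\ni0$ have size at most $m+1$, and let $w$ list the non-blank letters indexed by $B\setminus\{0\}$. The commutation used in (a) gives $\Phi^B=P_tF(y\overline w)+o(1)$, uniformly. The claim follows after halving $\tau$.
\end{proof}

\subsection{Growing the seed}
As long as the soft indicator is not concentrated, we can raise its mean in one of two ways. If $H_a'$ is large, we let time run. If it is not, we append a booster to the seed. Since $H_a\le1$, neither can go on for long. This gives the next proposition, which implies Theorem~\ref{th:main}(i).

\begin{proposition}[Existence of a seed]\label{pr:seed}
For $\varepsilon\in(0,1/2)$ and $\delta\in(0,1)$, there is $k=k(\varepsilon,\delta)$ such that every pair $(G,\mu)$ admits a $k$-seed $Y$ with
\[
\tmix^Y(\varepsilon)\le\tmix(1-\varepsilon)+\delta T+\frac k\gap.
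\]
\end{proposition}
\begin{proof}
Take $m,\tau,a_0$ from Proposition~\ref{pr:boost} with $v:=\varepsilon^3/32$ and $\Lambda:=24/\delta$. Define
\[
a:=\min\left\{a_0,\frac{\tau^3}{2(2m)^m}\right\},\qquad A_0:=1,\qquad A_{j+1}:=\frac{(j+1)m+1}{\tau}A_j.
\]
Let $H^Y$ be the function $H_a$ for the walk started from $\overline Y$, and let $t_0:=\tmix(1-\varepsilon)+\delta T/2$. A pair $(Y,t)$ with $t\ge t_0$ is said to be \emph{at level $j$} if
\begin{gather}
|Y|\le jm,\qquad\PP(w\sqsubseteq Y)\le A_j(2T)^{|w|}\mu(w)\quad\text{for all }w,\label{level1}\\
H^Y(t)\ge\frac\varepsilon2+\frac{2(t-t_0)}{\delta T}+\frac{j\tau}2.\label{level2}
\end{gather}
The empty word at time $t_0$ is at level $0$, because $u(1+u)^{-a}\ge(u\wedge1)/2$ and $1-\dd(t_0)\ge\varepsilon$. On the other hand, \eqref{level2} forces
\[
j\le2/\tau\qquad\text{and}\qquad t\le\tmix(1-\varepsilon)+\delta T\le2T.
\]
Let $j$ be the highest level attained. Fix a word $Y$ attaining it, and let $t$ be the largest time for which $(Y,t)$ is at level $j$. Then $(H^Y)'(t)\le2/(\delta T)$. Let $f$ be the density of $Z:=\overline YX_t$, and $F:=(1+f)^{-a}$. We claim that
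\begin{equation}\label{claim}
\Var\,F(Z)<v.
\end{equation}

Suppose not. By Lemma~\ref{lm:prod}, and since $6t(H^Y)'(t)\le\Lambda$, Proposition~\ref{pr:boost} applies. We obtain an event $E$ of probability at least $\tau$, and a subword $W$ of the jumps with $|W|\le m$, such that $P_tF(\overline Y\,\overline W)\ge H^Y(t)+\tau$ on $E$. Let $W$ be empty outside $E$. Let $Y'$ be the concatenation $YW$ conditioned on $E$. We show that $(Y',t)$ is at level $j+1$.

If $w\sqsubseteq YW$, then $w$ splits into a prefix that is a subword of $Y$ and a suffix that is a subword of the jumps during $[0,t]$. There are at most $(j+1)m+1$ splittings, the jumps are independent of $Y$, and $t\le2T$. Hence $Y'$ satisfies \eqref{level1} with $j+1$ in place of $j$.

Next, let $X'$ be a fresh copy of the walk, and let $f'$ be the density of $Z':=\overline{Y'}X'_t$. By construction, $\EE F(Z')\ge H^Y(t)+\tau$. Conditionally on $Y$, the word $W$ satisfies the hypothesis of Lemma~\ref{lm:plant} with $A=1$. So, for every $g\colon G\to[0,\infty)$,
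\[
\big(\EE\, g(Z')\big)^2\le\tau^{-2}\big(\EE\, g(\overline Y\,\overline WX'_t)\big)^2\le\tau^{-2}(2m)^m\,\EE\big[g(Z)^2\big].
\]
For $g=f'/f$ we have $\EE[g(Z)^2]=\EE\,g(Z')$, and therefore $\EE\,g(Z')\le\tau^{-2}(2m)^m$. The first part of \eqref{phi} gives $(1+f')^{-a}\ge F-a(\log g)_+\ge F-ag$. By the choice of $a$,
\[
H^{Y'}(t)\ge\EE F(Z')-a\,\EE\, g(Z')\ge H^Y(t)+\frac\tau2.
\]
This contradicts the maximality of $j$ and proves \eqref{claim}.

Since $\EE F(Z)\ge\varepsilon/2$, Chebyshev's inequality gives $\PP(F(Z)<\varepsilon/4)\le\varepsilon/2$. Thus $\PP(f(Z)>B)\le\varepsilon/2$ for $B:=(4/\varepsilon)^{1/a}$, and Lemma~\ref{lm:finish} yields
\[
\tmix^Y(\varepsilon)\le t+\frac{\log(2\sqrt B/\varepsilon)}{\gap}.
\]
Finally, \eqref{level1} and $j\le2/\tau$ show that $Y$ is a $k$-seed once $k$ is large in terms of $\varepsilon$ and $\delta$.
\end{proof}

\section{Proof of the symmetry criterion}
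In this section the walk starts from the identity. For a given $t>0$, we write $f$ for the density of $X_t$ and call $D:=\log(1+f)$ the \emph{deficiency}. It is invariant under conjugation and under all automorphisms preserving $\mu$, and $F_{a,t}=e^{-aD}$.

An effective seed removes most of the deficiency. We show that one of its letters must, by itself, remove a fixed fraction of it. By symmetry the whole orbit of that letter does too, and this can only last for a short time.

\subsection{Jumps rarely cooperate}
Fix $\gamma\in(0,1)$ and $K>0$. For $x,z\in G$, write
\[
x\succ z\qquad\text{if}\qquad D(x)\ge K/2\quad\text{and}\quad D(z)\le(1-\gamma)D(x).
\]
We extend $D$ and $\succ$ to configurations through the map $\xi\mapsto X(\xi)$. Suppose that $K\ge12/\gamma$ and $x\succ z$. For $\frac1{2D(x)}\le a\le\frac1{D(x)}$, we have $a\le2/K$ and $F_{a,t}(z)-F_{a,t}(x)\ge\gamma/(2e)\ge\gamma/6\ge a$. For these values of $a$, therefore,
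\begin{equation}\label{drop}
\ell_a\big(F_{a,t}(z)-F_{a,t}(x)\big)\ge\frac\gamma6,\qquad\ell_a\big(F_{a,t}(x)-F_{a,t}(z)\big)\ge\frac{\gamma^2}{36a}.
\end{equation}
Call a configuration $\xi$ \emph{irregular} if it contains either of the following:
\begin{itemize}
\item a \emph{harmful point} $p$, meaning that $\xi\succ\xi\setminus p$;
\item a \emph{cooperating pair} $p\ne p'$, meaning that $\xi\setminus p\succ\xi$, $\xi\setminus p'\succ\xi$ and
\[
D(\xi)+D(\xi\setminus\{p,p'\})\le(1-\gamma)\big(D(\xi\setminus p)+D(\xi\setminus p')\big).
\]
\end{itemize}
The next lemma is a pointwise relative of the monotonicity and submodularity of entropy under convolution \cite{KV}.

\begin{lemma}[Irregularity is rare]\label{lm:irr}
There is $C=C(\gamma)$ such that, for all $K\ge C$ and $t>0$,
\[
\PP(\omega\text{ is irregular})\le C\,\Theta(t)+\frac1{K^2},\qquad\text{where}\quad\Theta(t):=t\int_0^{2/K}H_a'(t)\,\dd a.
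\]
\end{lemma}
\begin{proof}
Integrating Lemma~\ref{lm:prod} over $a\in(0,2/K]$ and using \eqref{drop}, we get
\begin{equation}\label{rates}
t\sum_s\mu(s)\,\PP(X_ts\succ X_t)\le C'\Theta(t),\qquad t\sum_s\mu(s)\,\EE\left[\frac{\one_{X_t\succ X_ts}}{D(X_t)}\right]\le C'\Theta(t),
\end{equation}
with $C'=C'(\gamma)$. By the Mecke formula and (b), the first quantity is the expected number of harmful points. The second equals $\EE\,\psi(X_t)$, where
\[
\psi(z):=t\sum_s\mu(s)\,\kappa(zs^{-1},z),\qquad\kappa(x,z):=\frac{f(x)}{f(z)}\,\frac{\one_{x\succ z}}{D(x)}.
\]
So $\PP(\psi(X_t)>1)\le C'\Theta(t)$, and it remains to count cooperating pairs on $\{\psi(X_t)\le1\}$.

Insert two independent jumps $u,u'\sim\mu$ at fixed times $r<r'$. This changes the product from $x=g_1g_2g_3$ to $z=g_1ug_2u'g_3$, where $g_1,g_2,g_3$ are the three increments. Put $s':=g_3^{-1}u'g_3$ and $s:=(g_2u'g_3)^{-1}u(g_2u'g_3)$. Then $x,s',s$ are independent, $s$ and $s'$ have law $\mu$, and $z=xs's$. Deleting $u$ alone gives $z_1:=zs^{-1}$, and deleting $u'$ alone gives $z_2:=z(s')^{-1}$.

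Take $K$ so large that $e^{K/2}\ge2$ and $2e^{-\gamma d}\le1/(Kd)$ for all $d\ge K/2$. If the inserted pair cooperates, then
\[
f(x)f(z)\le e^{(1-\gamma)(D(z_1)+D(z_2))}\le\prod_{i=1}^2 2f(z_i)e^{-\gamma D(z_i)}\le\frac{f(z)^2}{K^2}\,\kappa(z_1,z)\,\kappa(z_2,z).
\]
Apply the Mecke formula and change variables from $x$ to $z$. The expected number of cooperating pairs on $\{\psi(X_t)\le1\}$ is then at most
\[
\frac{t^2}{K^2}\sum_{z\colon\psi(z)\le1}\frac{f(z)}{|G|}\sum_{s,s'}\mu(s)\mu(s')\,\kappa(z_1,z)\,\kappa(z_2,z)=\frac{\EE\big[\psi(X_t)^2\one_{\psi(X_t)\le1}\big]}{K^2}\le\frac1{K^2}.\qedhere
\]
\end{proof}

\begin{lemma}[One letter suffices]\label{lm:one}
For each $k\ge1$ there is $\gamma\in(0,1)$ with the following property. Let $\omega,\zeta$ be disjoint configurations with $|\zeta|\le k$, $D(\omega)\ge K$ and $D(\omega\cup\zeta)\le D(\omega)/2$. If no $\omega\cup J$ with $J\subseteq\zeta$ is irregular, then $\omega\succ\omega\cup p$ for some $p\in\zeta$.
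\end{lemma}
\begin{proof}
Let $c:=4^{-k}/2$, and choose $\gamma\le c$ with $(1-\gamma)^{-k}\le1+c$. Define the relative drops $b_J:=1-D(\omega\cup J)/D(\omega)$. As there are no harmful points, induction on $|J|$ gives $D(\omega\cup J)\le(1-\gamma)^{-|J|}D(\omega)$. Hence $b_J\ge-c$ for all $J\subseteq\zeta$.

The inequality $b_J\ge4^{|J|}c$ holds for $J=\zeta$ and fails for $J=\emptyset$. Take a minimal $J$ for which it holds. If $|J|=1$, we are done. Otherwise, pick distinct $p,p'\in J$, and set $\xi:=\omega\cup J$ and $b:=4^{|J|-1}c\in[4c,1/8]$. In units of $D(\omega)$, we have
\[
D(\xi)\le1-4b,\qquad D(\xi\setminus p),\,D(\xi\setminus p')\in[1-b,2],\qquad D(\xi\setminus\{p,p'\})\le1+c.
\]
It follows that $\xi\setminus p\succ\xi$ and $\xi\setminus p'\succ\xi$. In the same units,
\[
D(\xi\setminus p)+D(\xi\setminus p')-D(\xi)-D(\xi\setminus\{p,p'\})\ge2b-c\ge4\gamma\ge\gamma\big(D(\xi\setminus p)+D(\xi\setminus p')\big).
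\]
So $p,p'$ cooperate in $\xi$, a contradiction.
\end{proof}

\subsection{From one jump to its orbit}
\begin{proof}[Proof of Theorem \ref{th:sym}]
Assume that the product condition holds and cutoff fails. Along a subsequence, $\wmix(\varepsilon)\ge4\delta T$ for some fixed $\varepsilon\in(0,1/2)$ and $\delta\in(0,1)$. Throughout, $n$ is large and constants depend only on $\varepsilon$ and $\delta$. Set
\[
K:=\delta\,\gap\,T\to\infty,\qquad I:=\tmix(1-\varepsilon)+[\delta T,2\delta T]\ \subseteq\ [\delta T,3T].
\]
Proposition~\ref{pr:seed}, with parameters $(\varepsilon/8,\delta/2)$, provides a constant $k$ and a $k$-seed $Y$ such that $\dd_Y\le\varepsilon/8$ on $I$. Take $\gamma$ from Lemma~\ref{lm:one}. Each $H_a$ is non-decreasing with values in $[0,1]$, so $\int_I\Theta\le6T/K$. Hence the set $I':=\{t\in I\colon\Theta(t)\le12/(\delta K)\}$ has measure at least $\delta T/2$.

Fix $t\in I'$, and plant $Y$ in $[0,t]$ to obtain $\zeta$. Since $\dd(t+\delta T)>\varepsilon$, Lemma~\ref{lm:finish} with $B=e^K$ gives $\PP(D(\omega)\ge K)\ge\varepsilon/2$. On the other hand,
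\[
\PP\big(D(\omega\cup\zeta)>K/2\big)\le\dd_Y(t)+\cU(D>K/2)\le\frac\varepsilon8+2e^{-K/2}\le\frac\varepsilon4.
\]
By Lemma~\ref{lm:irr}, $\omega$ is irregular with probability $O(1/K)$. By Lemma~\ref{lm:plant} with $A=k\delta^{-k}$, the probability that some $\omega\cup J$ with $J\subseteq\zeta$ is irregular is then $O(K^{-1/2})$. So Lemma~\ref{lm:one} applies with probability at least $\varepsilon/8$.

Since $\zeta$ is independent of $\omega$, some deterministic point $p=(r,s)$ satisfies $\PP(\omega\succ\omega\cup p)\ge\varepsilon/(8k)$. Let $g_1,g_2$ be the increments before and after time $r$. The pair $(g_1g_2,g_1sg_2)$ is conjugate to $(g_2g_1,g_2g_1s)$, and $g_2g_1$ has the law of $X_t$. Therefore
\begin{equation}\label{letter}
\PP(X_t\succ X_ts)\ge\frac\varepsilon{8k}.
\end{equation}

A single jump cannot remove much deficiency. To see this, apply Lemma~\ref{lm:plant} to the one-letter word $s$ and the function $g(z):=f(zs^{-1})/f(z)$. As $sX_t$ and $X_ts$ have the same law and $\EE[g(X_t)^2]=\EE\,g(X_ts)$, we get $\EE\,g(X_ts)\le2\max\{1,1/(t\mu(s))\}$. Thus
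\[
\EE\,e^{D(X_t)-D(X_ts)}\le1+\EE\left[\frac{f(X_t)}{f(X_ts)}\right]\le3+\frac2{\delta\mu_\star T}.
\]
Let $L:=C\log(2+1/(\mu_\star T))$ for a large constant $C$. Markov's inequality and \eqref{letter} give
\[
\PP\big(X_t\succ X_ts,\ D(X_t)\le L\big)\ge\frac\varepsilon{16k}.
\]
In particular $L\ge K/2$. This probability is constant along the orbit of $s$, whose mass is at least $\morb$. Lemma~\ref{lm:prod} and \eqref{drop} now yield
\[
\int_{1/(2L)}^{2/K}H_a'(t)\,\frac{\dd a}a\ \ge\ \frac\morb6\cdot\frac\varepsilon{16k}\cdot\frac{\gamma\log2}6.
\]
Integrating over $t\in I'$ gives $\log(4L/K)\ge c\,\morb T$ for a constant $c>0$. This contradicts \eqref{criterion}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:hom}]
Here $\morb=1$ and $\mu_\star=1/|S|$. Since $\gap\le2$, the product condition implies $T\to\infty$. The first claim thus follows from Theorem~\ref{th:sym}. For the second, with probability at least $3/4$ the walk makes at most $4T$ jumps by time $T$. It then lies in a fixed set of size at most $(|S|+1)^{4T}$. As $\dd(T)<1/4$, this size is at least $|G|/2$. Hence $T\ge\log(|G|/2)/(4\log(|S|+1))$, which is $\gg\log\log|G|$ in the stated range of degrees.
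\end{proof}

\section{Proof of sharpness}
\subsection{Constraint satisfaction problems as random walks}
Let $M$ be a finite set of \emph{assignments}. Let $(C_j)_{j\in J}$ be a finite family of \emph{constraints}, each identified with the set of assignments that violate it. Assume that every assignment violates at least a fraction $p>0$ of the constraints. Draw uniformly random constraints at rate one, and let $\mathrm{sat}(t)$ be the probability that those drawn by time $t$ are satisfiable, meaning that they do not cover $M$.

For a prime $q\ge3$, define a symmetric jump distribution $\mu$ on $G=\FF_q^M$ as follows: choose $j\in J$ uniformly, then choose a uniform vector whose support is exactly $C_j$. If the sets $C_j$ are distinct and form an orbit under a group of permutations of $M$, this is simple random walk on a homogeneous Cayley graph. Indeed, permuting and rescaling coordinates are automorphisms.

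\begin{lemma}[Thresholds are mixing profiles]\label{lm:csp}
The non-trivial Fourier coefficients of $\mu$ have modulus at most $1-p/2$, and
\[
\mathrm{sat}(t)-\frac{|M|}q\ \le\ \dd(t)\ \le\ \mathrm{sat}(t)+\frac{t|M|}q.
\]
The lower bound also holds for $\dd_Y(t)$, if the supports of the letters of $Y$ are added to the constraints drawn.
\end{lemma}
\begin{proof}
The Fourier coefficient at a frequency with support $B\ne\emptyset$ is the average over $j$ of $(1-q)^{-|B\cap C_j|}$. At least a fraction $p$ of these terms have modulus at most $1/2$, which proves the first claim.

If the constraints are satisfiable, the position of the walk has a zero coordinate. This event has $\cU$-measure at most $|M|/q$, which gives both lower bounds. For the upper bound, couple each jump with a uniform vector of $\FF_q^{C_j}$, at a cost of at most $|M|/q$ per jump. Given constraints that cover $M$, the sum of the modified jumps is uniform on $G$.
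\end{proof}

Every non-trivial increasing property of subsets of $J$ can be encoded in this way. Take for $M$ the family of subsets lacking the property, and for $C_j$ those members of $M$ that avoid $j$. A set of constraints is then unsatisfiable exactly when it has the property. So the cutoff problem on abelian groups contains the sharp-threshold problem for arbitrary monotone properties. For random $3$-SAT, for instance, cutoff of the associated walk amounts to Friedgut's theorem \cite{FB}. Our examples come from two coarse thresholds.

\subsection{Reaching the critical degree}
\begin{proof}[Proof of Theorem \ref{th:sharp}(i)]
We use random $2$-XORSAT, whose threshold is known to be coarse; see \cite{PY} and the references there. Let $M=\FF_2^n$, with the $n(n-1)$ constraints $x_i+x_j=b$ for $i<j$ and $b\in\FF_2$. They form an orbit under translations and coordinate permutations, and $p=1/2$. We need three elementary estimates.
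\begin{itemize}
\item A union bound over assignments gives $\mathrm{sat}(2n)\le2^ne^{-n}\to0$.
\item By time $cn$, each constraint is present independently with probability $1-e^{-c/(n-1)}$. The probability that no pair $\{i,j\}$ carries both of its constraints tends to $e^{-c^2/2}$. Hence $\mathrm{sat}(n/5)\le e^{-1/50}+o(1)$.
\item An unsatisfiable system contains a cycle, possibly of length two. At time $n/4$, the expected number of cycles is at most $(1+o(1))\sum_{j\ge2}2^{-j}/(2j)$. Hence $\mathrm{sat}(n/4)\ge3/4$ for large $n$.
\end{itemize}
Choose a prime $q\in[4^n,2\cdot4^n]$, and let $(G_1,S_1)$ be the resulting group and generating set. By Lemma~\ref{lm:csp}, its distance to equilibrium is $\mathrm{sat}(t)+o(1)$ for $t\le2n$.

To adjust the ratio $\log|G|/\log|S|$, we add a large factor that mixes earlier, in the spirit of \cite[Section 3.3]{BHS}. Both factors will move at each jump, which preserves homogeneity. Let $Q:=|G_1|=q^{2^n}$ and $r:=\lfloor n/10\rfloor$. Let $G_2$ be the additive group of $r\times r$ matrices over $\FF_Q$, and $S_2$ the set of matrices of rank one. This set is symmetric, and is an orbit under left and right multiplication by invertible matrices. So $G:=G_1\times G_2$ and $S:=S_1\times S_2$ define an undirected homogeneous Cayley graph.

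The uniform law on $S_2$ is within $2Q^{-r}$ in total variation of the law of $uv^\top$, where $u,v\in\FF_Q^r$ are independent and uniform. The Fourier coefficient of $uv^\top$ at a matrix $B\ne0$ is $\PP(Bv=0)\le1/Q$. Fourier coefficients on $G$ are products of those on the factors, so $\gap\ge1/4$ for large $n$.

A sum of $r+1$ independent copies of $uv^\top$ is uniform as soon as the vectors $u$ span $\FF_Q^r$, which has probability at least $1-1/Q$. The second factor is therefore within $o(1)$ of uniform after any number of jumps exceeding $r$. Given the number of jumps, the two factors are independent. It follows that $\dd(t)=\mathrm{sat}(t)+o(1)$ for $n/5\le t\le2n$.

The three estimates now give $n/4\le\tmix\le2n$ and $\wmix(1/100)\ge n/20$, so there is no cutoff. Finally, $|G|=Q^{1+r^2}$ and $Q^{2r-2}\le|S|\le Q^{2r+1}$, while $\log\log Q$ is of order $n$. All four quantities in the statement are thus of order $n$.
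\end{proof}

\subsection{Forcing long seeds}
\begin{proof}[Proof of Theorem \ref{th:sharp}(ii)]
Let $\ell:=k+1$ and $M:=\{1,\dots,\ell\}^n$, with the $\ell n$ constraints $x_j\ne i$. They form a single orbit, and $p=1/\ell$. Choose a prime $q\ge n^2\ell^n$. Lemma~\ref{lm:csp} gives $\gap\ge1/(2\ell)$.

A system is unsatisfiable exactly when some variable has received all $\ell$ of its constraints. Fix $u>0$ and let $t:=u\ell n^{1-1/\ell}$. By that time, each constraint is present independently with probability $\pi\sim un^{-1/\ell}$. Hence
\[
\dd(t)=(1-\pi^\ell)^n+o(1)\ \longrightarrow\ e^{-u^\ell}.
\]
So $\tmix$ is of order $n^{1-1/\ell}$ and there is no cutoff.

Now add $k<\ell$ arbitrary constraints, chosen independently of the walk. They can destroy satisfiability only if one of the variables they involve has also received a constraint from the walk. This has probability at most $k\ell\pi\to0$. By Lemma~\ref{lm:csp}, $\dd_Y(t)\ge e^{-u^\ell}-o(1)$, uniformly over random words $Y$ of length at most $k$. As $u\mapsto e^{-u^\ell}$ is continuous and strictly decreasing, $\gain_k(\varepsilon)\ll\tmix$ for every $\varepsilon\in(0,1/2)$.
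\end{proof}

\end{document}
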